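\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathsf X}
\newcommand{\Y}{\mathsf Y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\title[Waring's problem for powers and recurrences]{Waring's problem for powers and linear recurrences\\ modulo an arbitrary integer}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Waring's problem, linear recurrences, sum of digits, entropy}
\subjclass[2020]{Primary 11P05, 11B13; Secondary 11A63, 11B37, 11L07, 94A17.}

\begin{document}

\begin{abstract}
We prove that, for a fixed $g\ge2$ and a modulus $m$ coprime to $g$ and composed of primes from a fixed finite set, every residue class is a sum of $O_\eps((\log m/\log N)^{1+\eps})$ of the first $N$ powers of $g$, for all $\log_g m\le N\le m$. The exponent $1$ is optimal, while the reduction to Vinogradov's mean value theorem cannot give an exponent below $2$. For an arbitrary modulus coprime to $g$ we determine the number of summands up to an $\eps$-th power and a factor $\log\log m$. Allowing signs, we obtain similar results for all linear recurrences with no characteristic root on the unit circle.
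\end{abstract}
\maketitle

\section{Introduction}
Let $g\ge2$ be a fixed integer and let $m\ge2$ be coprime to $g$. For $N\ge2$, let $r(m,N)$ be the least $r$ such that every residue class modulo $m$ is a sum of at most $r$ of the numbers $1,g,\dots,g^{N-1}$, repetitions being allowed. Every class then contains an integer below $rg^N$ whose digits in base $g$ have sum at most $r$. Put
\[
\lambda=\frac{\log m}{\log N}.
\]
Counting the available sums gives $r(m,N)\gg\lambda$. The problem is to decide whether, for each individual modulus, counting gives essentially the right answer.

The classical approach goes through exponential sums. When $m$ is a power of a fixed odd prime, Korobov \cite{Kor} used Vinogradov's method to prove a bound of the form
\begin{equation}\label{korobov}
\Big|\sum_{n\le N}e^{2\pi i ag^n/m}\Big|\ll N^{1-c/\lambda^2},\qquad (a,m)=1,
\end{equation}
which is non-trivial for $\log N\gg(\log m)^{2/3}$ (see \cite{Va} for an account, and for moduli with several fixed prime factors). This leads to about $\lambda^3$ summands. The method replaces $g^n$ by a polynomial of degree about $\lambda$. Even with the sharp mean value theorem \cite{BDG}, the associated Vinogradov system needs $\gg\lambda^2$ variables.

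For other moduli the main tool has been the sum-product phenomenon. The estimates of Bourgain, Glibichuk and Konyagin \cite{BGK} for primes, and of Bourgain \cite{Bo} in general, bound the number of summands in terms of $\lambda$ when $g$ has large order modulo the divisors of $m$, but these bounds grow at least exponentially. For subgroups of a prime field, bounds of order $4^\lambda$ come from \cite{GK,CP}, and Konyagin \cite{Kon} found the bound $(\log m)^{2+\eps}$. Stronger results are known for almost all primes \cite{Ga,El}, and linear recurrences in prime fields are treated in \cite{BBG}.

In this paper we show that counting does give the right exponent. Since the powers of $g$ must also cover the classes modulo each divisor of $m$, the relevant quantity is
\[
\Lambda(m,N)=\max_{q\mid m,\ q>1}\frac{\log q}{\log\big(1+\min(N,\ord_q g)\big)}.
\]

\begin{theorem}\label{all}
Let $\eps>0$. For every $m$ coprime to $g$ and every $N\ge\max(2,\log_g m)$,
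\[
\Lambda(m,N)\le r(m,N)\ll_{g,\eps}\Lambda(m,N)^{1+\eps}\log\log 3m .
\]
\end{theorem}

The last factor can be removed for Korobov's moduli, and also for primes.

\begin{theorem}\label{fixed}
Let $\eps>0$ and $\max(2,\log_g m)\le N\le m$. If all prime factors of $m$ lie in a finite set $\mathcal S$, then
\[
r(m,N)\ll_{g,\mathcal S,\eps}\lambda^{1+\eps}.
\]
If $m$ is prime and $N\le\ord_m g$, then $r(m,N)\ll_{g,\eps}\lambda^{1+\eps}$.
\end{theorem}

Theorem \ref{all} is a special case of a result on linear recurrences. Fix a non-constant monic $P\in\Z[x]$ with $P(0)\ne0$ and with no zero on the unit circle. Put $\Sigma=\{1\}$ if $P=x-g$ with $g\ge2$, and $\Sigma=\{1,-1\}$ otherwise. A \emph{$P$-ring} is a finite non-zero quotient $G$ of $\Z[x,x^{-1}]/(P)$. Let
\[
\A_N=\{0\}\cup\{\sigma x^n:\sigma\in\Sigma,\ 0\le n<N\}\subset G,\qquad
\Lambda(G,N)=\max_{K}\frac{\log|G/K|}{\log|\A_N\bmod K|},
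\]
where $K$ runs over the proper ideals. Let $r(G,N)$ be the least $r$ for which the $r$-fold sumset $r\A_N$ is all of $G$.

\begin{theorem}\label{ring}
There is a constant $C_P$, equal to $1/\log g$ when $P=x-g$, such that for every $P$-ring $G$, every $N\ge C_P\log|G|$ and every $\eps>0$,
\[
\Lambda(G,N)\le r(G,N)\ll_{P,\eps}\Lambda(G,N)^{1+\eps}\log\log3|G| .
\]
\end{theorem}

The following consequence applies, for instance, to the Fibonacci numbers.

\begin{corollary}\label{rec}
Let $(u_n)$ be a linear recurrence of integers with characteristic polynomial $P$. Let $m\ge2$ be composed of primes from a finite set $\mathcal S$, none of which divides $P(0)$ or all the $u_n$. If $\max(2,C_P\deg P\log m)\le N\le m$, then every class modulo $m$ is a sum of $O_{P,\mathcal S,\eps}(\lambda^{1+\eps}\log\log3m)$ terms $\pm u_n$ with $0\le n<N$.
\end{corollary}

As in Vinogradov's method, we first show that sums of few terms are well spread, and then exploit a bilinear structure, here $x^{n+n'}=x^nx^{n'}$. The role of the mean value theorem is played by the following estimate for the Shannon entropy $H$.

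\begin{theorem}\label{entropy}
For every $\eps>0$ there are $B$ and $C$, depending only on $P$ and $\eps$, with the following property. Let $G$ be a $P$-ring, let $L\ge\max(2,\log|G|)$ and let $\theta_0,u\in[1/L,1/2]$. Let $X$ be a random element of $G$ such that
\begin{enumerate}[label=(\roman*)]
\item the laws of $X$ and $tX$ are within $L^{-B}$ in total variation for $t\in\Sigma\cup\{x\}$;
\item $H(X\bmod K)\ge\theta_0\log|G/K|$ for every ideal $K$.
\end{enumerate}
If $X_1,\dots,X_n$ are independent copies of $X$ and $n\ge C\theta_0^{-1-\eps}u^{-\eps}$, then
\[
H(X_1+\dots+X_n)\ge(1-u)\log|G| .
\]
\end{theorem}

This is a finite analogue of the convolution theorem of Lindenstrauss, Meiri and Peres \cite{LMP} on the circle. Its proof uses the fibring inequality and the decrement strategy of Gowers, Green, Manners and Tao \cite{GGMT,GGMT2}. Cohen and Zakharov \cite{CZ} extended that strategy to variables of moderate doubling in $\mathbb F_2^n$, and our repeated passage to quotients follows theirs. Raghavan \cite{Ra} showed that, in any abelian group, the absence of a decrement forces regular growth of sums. The final step in \cite{GGMT,GGMT2,CZ} needs bounded torsion, which our groups do not have. In Lemma \ref{decrement} we replace it by an argument on a discrete cube, in which dilates are controlled through digit expansions, as in Bukh's work \cite{Bu}.

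\section{Background}
From now on all constants may depend on $P$. We let $G$ be a $P$-ring and $L\ge\max(2,\log|G|)$. All random variables take finitely many values.

\begin{lemma}\label{digits}
Every integer $w\ge1$ is congruent modulo $P$ to a sum of $O(\log 2w)$ terms $\sigma x^y$ with $\sigma\in\Sigma$ and $y=O(\log2w)$. For a suitable $C_P$ as in Theorem \ref{ring}, we have $r(G,N)\ll\log|G|$ whenever $N\ge C_P\log|G|$.
\end{lemma}
\begin{proof}
For $P=x-g$, expand in base $g$. Otherwise, $1/P$ has an absolutely convergent Laurent series on the unit circle. Approximating it by a rational Laurent polynomial and clearing denominators, we find an integer $b\ge1$ and $Q\in\Z[x,x^{-1}]$ with $Q\equiv b\pmod P$ and $\|Q\|_1\le b/2$, where norms refer to the coefficients.

Given $F\in\Z[x,x^{-1}]$, write $F=F_0+bF_1$ with $\|F_0\|_\infty<b$ and $\|F_1\|_\infty\le\|F\|_\infty/b$. Then $F\equiv F_0+QF_1$, and $\|F_0+QF_1\|_\infty\le b+\|F\|_\infty/2$. Starting from $F=w$, after $O(\log 2w)$ steps we have bounded coefficients and exponents $O(\log2w)$.

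Finally, every element of $G$ has the form $\sum_{i<\deg P}w_ix^i$ with $0\le w_i<|G|$. Multiplication by a power of $x$ permutes $G$ and makes all exponents non-negative.
\end{proof}

We write $I(A;B)$ for the mutual information. The Ruzsa distance is
\[
\dist(A,B)=H(A'-B')-\tfrac12H(A)-\tfrac12H(B),
\]
where $A',B'$ are independent copies of $A,B$. The first two parts of the next lemma are standard.

\begin{lemma}[see \cite{KV,GMT}]\label{calculus}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item For independent $A,B,C$ we have $H(A+B+C)-H(A+B)\le H(B+C)-H(B)$.
\item The Ruzsa distance satisfies the triangle inequality.
\item If $Q_1,\dots,Q_k$ are independent of each other and of $(Y_1,\dots,Y_k,T)$, then
\[
H\Big(\sum_i(Y_i+Q_i)\,\Big|\,T\Big)-H\Big(\sum_iQ_i\Big)\le\sum_i\big(H(Y_i+Q_i\mid T)-H(Q_i)\big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}[Proof of (iii)]
With $Y=(Y_i)_i$, the left side is $I(Y;\sum(Y_i+Q_i)\mid T)$. This is at most $I(Y;(Y_i+Q_i)_i\mid T)$, which is at most the right side by subadditivity.
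\end{proof}

\begin{lemma}[\cite{GGMT}, Lemma A.2]\label{bsg}
Let $S=A+B$, and let $A'$ be a copy of $A$ that is conditionally independent of it given $S$. Then
\[
H(A+A'\mid S)-H(A\mid S)\le3I(A;B)+2H(S)-H(A)-H(B).
\]
\end{lemma}
\begin{proof}
Put $B'=S-A'$ and $W=A-B'=A'-B=A+A'-S$. We have $H(W,A,B)=2H(A,B)-H(S)$, while $H(W,A)$ and $H(W,B)$ are at most $H(A)+H(B)$. Submodularity gives $H(W)\le H(S)+2I(A;B)$. Now subtract $H(A\mid S)=H(A,B)-H(S)$.
\end{proof}

\begin{lemma}[\cite{GMT}, Proposition 1.3]\label{tiny}
There is an absolute constant $\eps_0>0$ such that, if $\dist(A,B)\le\eps_0$, then for some subgroup $K$ both $A$ and $B$ are within Ruzsa distance $12\dist(A,B)$ of the uniform variable $U_K$ on $K$.
\end{lemma}

Fixing the value of a linear form destroys invariance under multiplication by $x$, so we keep all the values together. A \emph{family} is a pair $\X=(X,Z)$, where $X\in G$ and $Z$ takes values in some finite set. We identify families that differ by a relabelling of $Z$. For a subgroup $K$ and independent copies $(X_a,Z_a)$, put
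\begin{gather*}
H(\X)=H(X\mid Z),\qquad \X/K=(X\bmod K,Z),\qquad \X_K=(X,(X\bmod K,Z)),\\
n\X=(X_1+\dots+X_n,(Z_1,\dots,Z_n)),\qquad d(\X)=H(2\X)-H(\X).
\end{gather*}
\emph{Whenever copies of a family occur, all entropies are understood to be conditional on all the variables $Z_a$.} By Lemma \ref{calculus}(i), $H(n\X)$ is concave in $n$. We have $H(\X)=H(\X/K)+H(\X_K)$ and
\begin{equation}\label{fibres}
H(\X_K)\le H(2(\X_K))\le H((2\X)_K),
\end{equation}
so that $d(\X/K)\le d(\X)$.

Let $X'$ be a copy of $X$ that is conditionally independent of it given the \emph{same} $Z$, and put $d_0(\X)=H(X+X')-H(X)$. Parts (ii) and (iii) of Lemma \ref{calculus} give
\begin{equation}\label{minus}
H(X_1-X_2)-H(\X)\le2d(\X),\quad H(X-X')-H(\X)\le2d_0(\X),\quad d_0(n\X)\le nd_0(\X).
\end{equation}

Given a basis $v_1,\dots,v_n$ of $\Z^n$, put
\[
V_i=v_i\cdot(X_1,\dots,X_n),\qquad \X^{(i)}=(V_i,(V_1,\dots,V_{i-1},Z_1,\dots,Z_n)).
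\]
This is the construction underlying polar codes \cite{Ar}. We call $\X^{(i)}$ a family \emph{derived} from $\X$. It has \emph{complexity} at most $R$ if $n$ and all entries of the basis are at most $R$ in absolute value. For example, $n\X$ is derived from $\X$. Deriving twice gives a derived family, and the complexities multiply: use the tensor product of the two bases in lexicographic order.

For a unit $t\in G$, let $\tau_t(\X)$ be the least total variation distance between the laws of $(X,Z)$ and $(tX,\pi Z)$, where $\pi$ runs over all permutations. Then $\tau_{t^{-1}}=\tau_t$ and $\tau_{tt'}\le\tau_t+\tau_{t'}$. The \emph{defect} $\tau(\X)$ is the maximum of $\tau_t(\X)$ over $t\in\Sigma\cup\{x\}$. The constructions above commute with multiplication by $t$. Hence a derived family of complexity at most $R$ has defect at most $R\tau(\X)$, and $\X/K$ and $\X_K$ have defect at most $\tau(\X)$ when $K$ is an ideal.

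If the joint laws of two families $\X,\X'$ are within $\tau$ in total variation, then
\begin{equation}\label{continuity}
|H(\X)-H(\X')|\le2L\sqrt\tau .
\end{equation}
To see this for $\tau\le1$, couple them so that they differ with probability at most $\tau$, and condition on the indicator of this event. The indicator has entropy at most $2\sqrt\tau$, and the event contributes at most $\tau L$.

The first part of the next lemma is the fibring inequality of \cite{GMT,GGMT}.

\begin{lemma}\label{fibring}
Let $X_a',V_i'$ come from $n$ further independent copies of $\X$. Then
\[
\sum_iH(\X^{(i)})=nH(\X),\qquad
\sum_id(\X^{(i)})\le nd(\X)-I\big(V_1;(X_a+X_a')_a\mid V_1+V_1'\big).
\]
If $\Y$ is derived from $\X$ with complexity at most $R$, then for every subgroup $K$,
\begin{equation}\label{close}
H(\Y/K)=H(\X/K)+O_R(d(\X)).
\end{equation}
\end{lemma}
\begin{proof}
The first identity is the chain rule. With $S_i=V_i+V_i'$ we have $nH(2\X)=\sum_iH(S_i\mid S_{<i})$, and for $i\ge2$,
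\[
H(S_i\mid S_{<i})\ge H(S_i\mid V_{<i},V'_{<i})+I(S_i;V_1\mid S_{<i}).
\]
Summing over $i$ gives the inequality.

Write $V_i$ as a sum of $k\le R^2$ terms $\pm X_a$, and apply Lemma \ref{calculus}(iii) with new copies of $\X$ as the $Q$'s. By \eqref{minus} and concavity,
\[
H(\X^{(i)})\le H(V_i)\le H(k\X)+2kd(\X)\le H(\X)+3R^2d(\X).
\]
By the first identity, $H(\X^{(i)})$ and $H(V_i)$ are therefore both $H(\X)+O_R(d(\X))$. In particular $I(V_i\bmod K;V_{<i})\le I(V_i;V_{<i})\ll_Rd(\X)$. The same argument in $G/K$ gives $H(V_i\bmod K)=H(\X/K)+O_R(d(\X))$, and \eqref{close} follows.
\end{proof}

\begin{lemma}\label{linear}
Let $T=X_1+X_2+X_3+X_4$ and $I=I(X_1+X_2;X_1+X_3\mid T)$. Then
\[
2H(3\X)\le H(2\X)+H(4\X)+I+6d_0(\X).
\]
\end{lemma}
\begin{proof}
Write $d_0=d_0(\X)$. Given the $Z_a$, let $X_2',X_2''$ and $X_3'$ be new independent copies of $X_2$ and $X_3$. Put $Q=X_2'+X_3'$, so that $H(Q)=H(2\X)$. By Lemma \ref{calculus}(iii) and \eqref{minus},
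\begin{align*}
H(X_1+X_2+Q\mid T)&\le H(X_1+X_2+Q\mid X_1+X_3,T)+I\\
&\le H(X_2-X_3+Q)+I\le H(Q)+3d_0+I.
\end{align*}
Apply Lemma \ref{calculus}(iii) with $(Y_1,Q_1)=(X_1+X_2,Q)$ and $(Y_2,Q_2)=(-X_2,X_2'')$, and then Lemma \ref{calculus}(i). We get
\[
H(X_1+Q\mid T)\le H(X_1+Q+X_2''\mid T)\le H(Q+X_2'')+5d_0+I\le H(2\X)+6d_0+I .
\]
On the other hand, $H(X_1+Q,T)\ge H(X_1+Q)+H(T\mid X_1,Q)=2H(3\X)$.
\end{proof}

\section{Proof of Theorem \ref{entropy}}
\subsection{A decrement}
The following lemma is the main step.

\begin{lemma}\label{decrement}
For $0<\eta<1$ there are $R$ and $\delta>0$ with the following property. Suppose that $|\kappa|\le1-\eta$, that $d=d(\X)>0$ and that $L\sqrt{\tau(\X)}\le\delta d$. Then some family $\Y$, derived from $\X$ with complexity at most $R$, satisfies
\[
d(\Y)\le(1-\delta)d+\kappa\big(H(\Y)-H(\X)\big).
\]
\end{lemma}
\begin{proof}
Put $\xi=10^{-4}\eta^3$. We choose in turn a large power of two $j$, a large $R$ and a small $\delta$, all depending only on $P$ and $\eta$. Every family below has complexity bounded in terms of $j$ and $\eta$, and $R$ exceeds these bounds. The sign $\approx$ means equality up to $O_{\eta,j,R}(\delta d)$.

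Suppose that the conclusion fails, and put
\[
\psi(t)=d+\kappa(t-H(\X)),\qquad \rho=1+\kappa\in[\eta,2-\eta].
\]
Then $d(\Y)\ge\psi(H(\Y))-\delta d$ for all derived families of complexity at most $R$. Since $\psi$ is affine, Lemma \ref{fibring} shows that the sum of $d(\Y)-\psi(H(\Y))$ over the families coming from one basis is at most $0$. Hence
\begin{equation}\label{rigid}
d(\Y)\approx\psi(H(\Y)),\qquad\text{and consequently}\qquad d(2\Y)\approx\rho\,d(\Y).
\end{equation}
Now apply Lemma \ref{fibring} to $\Y$ with the basis $(1,\dots,1),e_2,\dots,e_n$. By \eqref{rigid},
\begin{equation}\label{indep}
I\Big(\sum_aY_a;(Y_a+Y_a')_a\,\Big|\,\sum_a(Y_a+Y_a')\Big)\approx0 .
\end{equation}
With $h_i=H(2^i\X)$, we also have $h_{i+1}-h_i\approx\psi(h_i)\approx\rho^id$.

\medskip\noindent\emph{Step 1: sums over half-cubes.}
Take independent copies $X_\omega$ indexed by $\omega\in\{0,1\}^j$, and put
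\[
T=\sum_\omega X_\omega,\qquad U_i=\sum_{\omega_i=1}X_\omega,\qquad A_k=U_1+\dots+U_k,\qquad a_k=H(A_k\mid T).
\]
Pair the vertices of the cube along direction $i$. Each $U_{i'}$ with $i'\ne i$ is a function of the sums over these pairs. So \eqref{indep} gives $I(U_i;(U_{i'})_{i'\ne i}\mid T)\approx0$, and thus $H(U_1,\dots,U_j\mid T)\approx\sum_iH(U_i\mid T)$. In particular,
\begin{equation}\label{halves}
I(A_k;A_{2k}-A_k\mid T)\approx0\qquad(2k\le j).
\end{equation}

The coefficients of $A_k$ are integers in $[0,j]$. By Lemma \ref{digits} we can write
\[
A_k=\sum_{l=1}^{2^s}t_l\sum_{\omega\in\Omega_l}X_\omega,\qquad s\ll\log\log j,
\]
with $s$ independent of $k$, sets $\Omega_l\subset\{0,1\}^j$, and multipliers $t_l=\sigma x^y$ where $y\ll\log j$. Let $s'$ be the least integer with $2^{s'}\ge2(2/\eta)^{s+1}$. Apply Lemma \ref{calculus}(iii) to these $2^s$ summands, taking for the $Q_l$ independent copies of $2^{j+s'}\X$. By \eqref{continuity} and the hypothesis on the defect, removing $t_l$ changes the $l$-th term on the right by an amount $\approx0$. Once $t_l$ is removed, concavity bounds this term by
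\[
2^{1-s'}(h_{j+s'}-h_{j+s'-1})\approx2^{1-s'}\rho^{j+s'-1}d .
\]
Since $\rho\ge\eta$, we have $2^{s+1-s'}\rho^{j+s'-1}\le\frac12\rho^{j+s+s'}$. Therefore, for small $\delta$,
\begin{equation}\label{cube}
a_k\le H(A_k)\le h_J\quad(k\le j),\qquad J=j+s+s'+1=j+O_\eta(\log\log j).
\end{equation}

\medskip\noindent\emph{Step 2: a family with $d_0$ much smaller than $d$.}
We have $a_1=2h_{j-1}-h_j$, so $\psi(a_1)\approx(1-\kappa)\rho^{j-1}d$. The points $a_1<h_{j-1}<h_j<\dots<h_J$ cut $[a_1,h_J]$ into $O_\eta(\log\log j)$ intervals. On each of them $\psi$ is at least $\eta/2$ times the length of the interval, as one checks at the endpoints.

Suppose that $a_{2k}-a_k>\xi\psi(a_k)$ for all $k=1,2,4,\dots,j/2$. By \eqref{cube} and induction, the numbers $a_1,a_2,a_4,\dots,a_j$ then increase within $[a_1,h_J]$, and each of our intervals contains at most $1+2/(\xi\eta)$ of them. This gives $\log j\ll_\eta\log\log j$, which is false for large $j$. So there is a first power of two $k\le j/2$ with
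\[
a_{2k}-a_k\le\xi D,\qquad\text{where } D=\psi(a_k).
\]
As $a_k\in[a_1,h_J]$, we have $D\gg_{\eta,j}d$. Thus all errors hidden in $\approx$ are negligible compared with $\xi D$.

Let $\Y=(A_k,(T,A_{2k},(Z_\omega)_\omega))$. It is derived from $\X$, because the forms $T,A_{2k},A_k$ and the $X_\omega$ with $\omega\ne0,e_1,e_{k+1}$ make up a basis. By symmetry $H(A_{2k}-A_k\mid T)=a_k$. So \eqref{halves} gives $H(\Y)\approx2a_k-a_{2k}$ and $a_{2k}\ge H(A_k\mid A_{2k}-A_k,T)\approx a_k$. Hence $|H(\Y)-a_k|\le2\xi D$. Now \eqref{rigid}, and Lemma \ref{bsg} applied conditionally on $T$, give
\[
d(\Y)\ge D/2,\qquad d_0(\Y)\le3\xi D .
\]

\medskip\noindent\emph{Step 3: the contradiction.}
Put $F(n)=H(n\Y)$ and $E=73\xi D$. Applying Lemma \ref{linear} to $n\Y$, and using \eqref{minus} and \eqref{indep}, we obtain
\[
F(3n)-F(2n)\le F(4n)-F(3n)+E\qquad(n=2,3,4).
\]
The differences $f_i=F(i+1)-F(i)$ are non-increasing, so this implies $f_{2n}\le f_{4n-1}+E$. Therefore
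\[
f_4\le f_7+E\le f_6+E\le f_{11}+2E\le f_8+2E\le f_{15}+3E,
\]
and $2d(4\Y)\le8f_4\le8f_{15}+24E\le d(8\Y)+24E$. By \eqref{rigid},
\[
\tfrac12\eta^3D\le(2-\rho)\rho^2d(\Y)\le25E<\tfrac15\eta^3D,
\]
which is impossible.
\end{proof}

\subsection{Finding an ideal}

\begin{lemma}\label{pfr}
There are constants $B_0,C_0$ such that, if $\tau(\X)\le L^{-B_0}$, then some ideal $K$ satisfies
\[
H(\X/K)+\big(\log|K|-H(\X_K)\big)\le C_0\,d(\X).
\]
Both summands on the left are non-negative.
\end{lemma}
\begin{proof}
Put $\eps_1=\min(\eps_0,1/100)$. Apply Lemma \ref{decrement} with $\kappa=0$ and $\eta=1/2$ repeatedly, as long as the current value of $d$ exceeds $\eps_1$. Since $d(\X)\le L$, there are $O(\log L)$ steps. The defect grows by a factor $L^{O(1)}$ in all, so every step is permitted if $B_0$ is large. We reach a family $\Y=(Y,Z)$ with $d(\Y)\le\min(\eps_1,d(\X))$. The values of $d$ decrease geometrically, so \eqref{close} gives
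\begin{equation}\label{transfer}
H(\Y/K)=H(\X/K)+O(d(\X))
\end{equation}
for every subgroup $K$, including $K=0$.

Let $Y_z$ be $Y$ conditioned on $Z=z$. Then $d(\Y)=\E_{z,z'}\dist(Y_z,-Y_{z'})$. Fix $z'$ for which the mean over $z$ is at most $d(\Y)$. Lemma \ref{tiny} gives a subgroup $K$ with $\dist(-Y_{z'},U_K)\le12d(\Y)$. Hence
\[
H(\Y/K)+\tfrac12\big(\log|K|-H(\Y)\big)=\E_z\dist(Y_z,U_K)\le13d(\Y).
\]
Together with \eqref{transfer}, this is the required inequality.

It remains to show that $K$ is an ideal. Put $K'=x^{-1}K$. By \eqref{continuity}, we have $|H(\Y/K')-H(\Y/K)|\le1/100$ if $B_0$ is large. The triangle inequality then gives
\[
\log|(K+K')/K|=\dist(U_K,U_{K'})\le0.27<\log2 .
\]
Thus $K'=K$.
\end{proof}

\begin{lemma}\label{moderate}
For $0<\eta<1$ there are $R_1,B_1,C_1$ with the following property. Let $\Phi(\cdot)$ denote either $H(\cdot)$, or a constant minus $H(\cdot)$. Suppose that
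\[
\tau(\X)\le L^{-B_1},\qquad \Phi(\X)\ge1/(4L),\qquad d(\X)\le(1-\eta)\Phi(\X).
\]
Then there are a derived family $\Y$ of complexity at most $R_1$ and an ideal $K$ such that $\Phi(\X)/C_1\le\Phi(\Y)\le C_1\Phi(\X)$ and
\[
H(\Y/K)\le\tfrac14\Phi(\Y),\qquad\big|\log|K|-H(\Y)\big|\le\tfrac14\Phi(\Y).
\]
\end{lemma}
\begin{proof}
Put $\beta=d(\X)/\Phi(\X)$. If $\beta>1/(4C_0)$, apply Lemma \ref{decrement} with $\kappa=\beta$ for the first choice of $\Phi$, and with $\kappa=-\beta$ for the second. This gives
\[
0\le d(\Y)\le\beta\big(\Phi(\Y)-\delta\Phi(\X)\big).
\]
So $\Phi(\Y)\ge\delta\Phi(\X)$. By \eqref{close}, also $\Phi(\Y)\le C\Phi(\X)$ with $C=C(\eta)$. It follows that $d(\Y)/\Phi(\Y)\le(1-\delta/C)\beta$. After $O_\eta(1)$ such steps the ratio is at most $1/(4C_0)$, and we apply Lemma \ref{pfr}. At each use of Lemma \ref{decrement} we have $d\gg_\eta1/L$, so all conditions on the defect hold when $B_1$ is large.
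\end{proof}

\subsection{Doubling the number of summands}
Put
\[
\theta(\X)=\min_K\frac{H(\X/K)}{\log|G/K|},
\]
where $K$ runs over the proper ideals.

\begin{lemma}\label{doubling}
For $0<\eta<1$ there are $c>0$ and $B_2$ with the following property. Suppose that $\tau(\X)\le L^{-B_2}$. Write $\theta=\theta(\X)$ and $\theta'=\theta(2\X)$, and assume that $1/L\le\theta'\le1-1/L$. Then
\begin{enumerate}[label=(\alph*)]
\item $\theta'-\theta\ge\theta'(1-\theta')/(2C_0+1)$;
\item if $\theta'\le c$, then $\theta'\ge(2-\eta)\theta$;
\item if $1-\theta'\le c$, then $1-\theta'\le\eta(1-\theta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Replace $G$ by a quotient in which the minimum $\theta'$ is attained, and put $\ell=\log|G|\ge\log2$. Then $H(2\X)=\theta'\ell$ and $H(\X)\ge\theta\ell$. By minimality and \eqref{fibres}, every ideal $K$ satisfies
\begin{equation}\label{reduced}
H(\X_K)\le H(2(\X_K))\le\theta'\log|K| .
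\end{equation}

For (a), take $K$ from Lemma \ref{pfr}. By \eqref{reduced}, $(1-\theta')\log|K|\le C_0d(\X)$. Hence
\[
\theta'\ell\le H(\X/K)+\log|K|+d(\X)\le\frac{2C_0+1}{1-\theta'}\,d(\X),
\]
and $d(\X)\le(\theta'-\theta)\ell$.

For (b) and (c), let $R_1,C_1$ come from Lemma \ref{moderate} with $\eta/2$ in place of $\eta$. A \emph{type} is a basis of complexity at most $R_1$ together with an index $a$. There are $O_\eta(1)$ types.

\medskip\noindent\emph{Case $\theta'\le c$.}
Suppose that (b) fails, and put $h=H(\X)$. Then $d(\X)\le(1-\eta)h$ and $h\ge\theta'\ell/2\ge1/(3L)$. We construct ideals $0=K_0\subset K_1\subset\cdots$. As long as $\theta'\log|K_i|\le\eta h/4$, \eqref{reduced} gives
\[
H(\X/K_i)\ge(1-\eta/4)h,\qquad d(\X/K_i)\le(1-\eta/2)H(\X/K_i).
\]
Apply Lemma \ref{moderate} to $\X/K_i$ with $\Phi=H$. It gives a type and an ideal $K_{i+1}\supset K_i$ such that $\log|K_{i+1}/K_i|\le2C_1h$ and
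\[
H(V_a\bmod K_i\mid V_{<a}\bmod K_i,\ V_a\bmod K_{i+1})\ge\tfrac34H(\Y)\ge h/(2C_1).
\]
For every type, the quantity $H(V_{\le a}\bmod K_i)$ lies in $[0,R_1h]$ and is non-increasing in $i$. For the type just found, it drops by at least $h/(2C_1)$. Thus only $O_\eta(1)$ steps are possible. But the construction continues for at least $\eta/(8C_1c)$ steps, which is a contradiction for small $c$.

\medskip\noindent\emph{Case $1-\theta'\le c$.}
Suppose that (c) fails. Put $u=1-\theta'$ and $\Delta=\ell-H(\X)$, so that $\eta\Delta<u\ell\le\Delta$. We construct ideals $G=K_0\supset K_1\supset\cdots$. Suppose that $\log|K_i|\ge\ell/2$, and let $\Phi(\cdot)=\log|K_i|-H(\cdot)$. Then $\Phi(\X_{K_i})\le\Delta$, and \eqref{reduced} gives
\[
\Phi(\X_{K_i})-d(\X_{K_i})\ge u\ell/2\ge\max\big(\eta\Delta/2,\,1/(3L)\big).
\]
So Lemma \ref{moderate} applies to $\X_{K_i}$. It gives a derived family $\Y$ and an ideal $K$, and we put $K_{i+1}=K\cap K_i$. The conditioning in $\Y$ determines its value modulo $K_i$. Hence $H(\Y/K_{i+1})=H(\Y/K)\le\Phi(\Y)/4$, and so $\log|K_{i+1}|$ is within $\Phi(\Y)/4$ of $H(\Y)$. With $\gamma=\log|K_i/K_{i+1}|$, we obtain
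\[
\tfrac34\Phi(\Y)\le\gamma\le\tfrac54\Phi(\Y),\qquad \eta\Delta/(2C_1)\le\Phi(\Y)\le C_1\Delta .
\]
For a type with forms $V=(V_1,\dots,V_n)$ and index $a$, put
\[
D_i=(n-a+1)\log|K_i|-H(V_{\ge a}\mid V_{<a},\ V\bmod K_i).
\]
Then $D_i\ge0$ and $D_0\le n\Delta$. Moreover,
\begin{align*}
D_i-D_{i+1}&=(n-a+1)\gamma-H(V_{\ge a}\bmod K_{i+1}\mid V_{<a},\ V\bmod K_i)\\
&\ge\gamma-H(V_a\bmod K_{i+1}\mid V_{<a},\ V\bmod K_i)\ge0 .
\end{align*}
For the type of $\Y$ the last entropy is $H(\Y/K_{i+1})$, so the drop is at least $\Phi(\Y)/2\ge\eta\Delta/(4C_1)$. Again only $O_\eta(1)$ steps are possible. But $\gamma\le2C_1c\ell/\eta$, so the construction continues for at least $\eta/(4C_1c)$ steps. This is a contradiction for small $c$.
\end{proof}

We can now prove Theorem \ref{entropy}. Regard $X$ as a family with constant $Z$, and put $\vartheta_i=\theta(2^i\X)$. This sequence is non-decreasing, and $\vartheta_0\ge\theta_0$. Choose $\eta$ with $(2-\eta)^{1+\eps}\ge2$ and $\eta^\eps\le1/2$. Lemma \ref{doubling} applies to $2^i\X$ as long as $\vartheta_{i+1}<1-u$ and $2^i\le L^{B-B_2}$. Among these indices $i$,
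\begin{itemize}
\item at most $(1+\eps)\log_2(1/\theta_0)$ have $\vartheta_{i+1}\le c$, by (b);
\item at most $O_\eps(1)$ have $c<\vartheta_{i+1}<1-c$, by (a);
\item at most $\eps\log_2(1/u)$ have $\vartheta_{i+1}\ge1-c$, by (c).
\end{itemize}
The total is $O_\eps(\log L)$, so the condition $2^i\le L^{B-B_2}$ holds throughout if $B$ is large. Hence $\vartheta_i\ge1-u$ for some $i$ with $2^i\ll_\eps\theta_0^{-1-\eps}u^{-\eps}$. Since $H(n\X)$ is non-decreasing in $n$, the theorem follows.\qed

\section{Proof of Theorems \ref{all} and \ref{ring}}
The lower bounds follow by counting in each quotient. For the upper bounds we first cover a coset of a large ideal.

\begin{lemma}\label{coset}
Let $\eps>0$, $N\ge C_P\log|G|$ and $\Lambda=\Lambda(G,N)$. There are an ideal $K$ with $|G/K|\le|G|^{1/2}$ and an integer $r\ll_\eps\Lambda^{1+2\eps}$ such that $r\A_N$ contains a coset of $K$.
\end{lemma}
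\begin{proof}
By dominated convergence, there is an absolute constant $0<\nu\le1/4$ such that $f(t)=(1+2t)^\nu-1$ satisfies
\begin{equation}\label{nu}
16\sum_{t\ge1}f(t)^3t^{-2}<1 .
\end{equation}
Put $\beta=\nu/\Lambda$, $u=\beta/2$, $\theta_0=1/(4\Lambda)$ and $L=10\nu^{-1}\log|G|$. Since $1\le\Lambda\le\log_2|G|$, we have $\theta_0,u\in[1/L,1/2]$. Let $B$ be as in Theorem \ref{entropy}.

\medskip\noindent\emph{Case $N<2L^B$.}
Here $\Lambda\ge\log|G|/\log(1+2N)\gg_\eps L/\log L$. So Lemma \ref{digits} gives the result with $K=G$.

\medskip\noindent\emph{Case $N\ge2L^B$.}
Put $M=\lceil N/2\rceil$, and let $y$ be uniform on $\{0,\dots,M-1\}$. For every $o\ge1$, each class modulo $o$ contains $y$ with probability at most
\begin{equation}\label{mass}
2/\min(M,o)\le4/t,\qquad\text{where } t=\min(N,o).
\end{equation}
Let $X=0$ with probability $1/2$, and otherwise let $X=\sigma x^y$ with $\sigma$ uniform on $\Sigma$. Its defect is at most $1/M\le L^{-B}$. If $x$ has order $o$ modulo a proper ideal $K$, then by \eqref{mass}
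\[
H(X\bmod K)\ge\max\big(\log2,\tfrac12\log t\big)\ge\tfrac14\log(1+2t)\ge\theta_0\log|G/K| .
\]
Theorem \ref{entropy} now gives $n\ll_\eps\Lambda^{1+2\eps}$ such that the set $\mathcal B=n\A_M$ has at least $|G|^{1-u}$ elements.

Choose an ideal $K$ and a coset $b+K$ that maximize $|\mathcal B\cap(b+K)|\,|K|^{\beta-1}$. Comparison with $G$ gives $|K|^\beta\ge|G|^{\beta-u}$, that is, $|G/K|\le|G|^{1/2}$. Let $W$ be uniform on $(\mathcal B-b)\cap K$. For an ideal $K'\subset K$, maximality shows that each coset of $K'$ contains $W$ with probability at most $|K/K'|^{\beta-1}$. Write $\widehat W(\chi)=\E\chi(W)$ for the characters $\chi$ of $K$. Parseval's identity gives
\begin{equation}\label{parseval}
\sum_{\chi\ne1,\ \chi|_{K'}=1}|\widehat W(\chi)|^2\le|K/K'|^\beta-1 .
\end{equation}

Put $\chi_y(w)=\chi(x^yw)$. Let $\mathcal C_t$ be the set of non-trivial characters for which the period $o$ of $y\mapsto\chi_y$ satisfies $\min(N,o)=t$. These characters are trivial on $K_t$, where $K_t=(x^t-1)K$ for $t<N$ and $K_N=0$. The kernel and cokernel of an endomorphism of a finite group have the same order. Hence, for $t<N$,
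\[
|K/K_t|\le|G/(x^t-1)G|\le(1+2t)^\Lambda .
\]
Also $|K|\le(1+2N)^\Lambda$. So \eqref{parseval} gives $\sum_{\chi\in\mathcal C_t}|\widehat W(\chi)|^2\le f(t)$ for all $t\le N$.

Put $E(\chi)=\E_y|\widehat W(\chi_y)|^2$. Since $\mathcal C_t$ is invariant under $\chi\mapsto\chi_y$, the last bound and \eqref{mass} give
\[
\sum_{\chi\in\mathcal C_t}E(\chi)\le f(t),\qquad\max_{\chi\in\mathcal C_t}E(\chi)\le4f(t)/t .
\]
For independent copies $y_1,\dots,y_6$ of $y$, the Cauchy--Schwarz inequality and \eqref{nu} yield
\[
\E\sum_{\chi\ne1}\prod_{i=1}^6|\widehat W(\chi_{y_i})|\le\sum_{\chi\ne1}E(\chi)^3<1 .
\]
Fix values of the $y_i$ for which the sum over $\chi$ is less than $1$. By Fourier inversion, $x^{y_1}W_1+\dots+x^{y_6}W_6$, with independent copies $W_i$ of $W$, takes every value in $K$. Thus $x^{y_1}\mathcal B+\dots+x^{y_6}\mathcal B$ contains a coset of $K$. This set lies in $6n\A_N$, because $2M-2<N$.
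\end{proof}

With the convention that the zero ring needs no summands, Lemma \ref{coset} gives
\begin{equation}\label{recursion}
r(G,N)\le r(G/K,N)+O_\eps\big(\Lambda(G,N)^{1+2\eps}\big),\qquad\log|G/K|\le\tfrac12\log|G| .
\end{equation}
Passing to a quotient does not increase $\Lambda$, and it preserves the hypothesis on $N$. After at most $1+\log_2\log_2|G|$ steps we reach the zero ring. Renaming $\eps$ proves Theorem \ref{ring}. Theorem \ref{all} is the case $P=x-g$, $G=\Z/m\Z$.\qed

\section{Proof of Theorem \ref{fixed} and Corollary \ref{rec}}
\subsection{Case of a prime modulus}
Here $\Lambda(m,N)\le\lambda$, and the ideal in Lemma \ref{coset} must be the whole ring. So one application of \eqref{recursion} suffices.

\subsection{Case of prime factors in $\mathcal S$}
Let $\alpha$ be a $p$-adic algebraic unit that is not a root of unity. The $p$-adic logarithm gives the standard bound $|\alpha^t-1|_p\gg_{\alpha,p}|t|_p$ for $t\ge1$.

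Let $G=\Z[x]/(P,m)$, where $m$ is coprime to $P(0)$ and has all its prime factors in $\mathcal S$. Suppose that $x$ has order $t$ modulo a proper ideal $K$. Then $|G/K|$ divides
\[
|\Z[x]/(P,x^t-1)|=\Big|\prod_{P(\alpha)=0}(\alpha^t-1)\Big|,
\]
and it is composed of primes dividing $m$. Therefore
\begin{equation}\label{order}
|G/K|\le Qt^{\deg P},\qquad Q=Q(P,\mathcal S).
\end{equation}
Treating $t<N$ and $t\ge N$ separately, we obtain $\Lambda(G,N)\ll_{\mathcal S}\lambda$ for $2\le N\le m$. The additive map $G\to\Z/m\Z$ given by $x^n\mapsto u_n$ is well defined and onto, so Corollary \ref{rec} follows from Theorem \ref{ring}.

Finally, let $P=x-g$. After at most $1+\log_2\lambda$ applications of \eqref{recursion}, we are left with a modulus $q\le N$. By \eqref{order}, the set $\A_N\bmod q$ has at least $q/Q$ elements, and it contains $0$ and $1$. Kneser's theorem gives $r(q,N)\ll Q$. Hence $r(m,N)\ll\lambda^{1+2\eps}\log2\lambda$, and renaming $\eps$ completes the proof of Theorem \ref{fixed}.\qed

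\section{Some possible improvements}
The bound $r(m,N)\ll\Lambda(m,N)$ is false in general. For $m=g^k-1$ and $N=k$ we have $\Lambda\asymp k/\log k$, while the inequality $\binom{r+k}{k}\ge m$ forces $r\gg k$. We do not know whether the factor $\log\log3m$ in Theorem \ref{all} can be dropped.

Our constants depend on $P$ through Lemma \ref{digits}, so the results are not uniform in the base $g$.

Finally, we do not improve the pointwise bound \eqref{korobov}. H\"older's inequality reduces that bound to counting all solutions of a congruence, whereas Theorem \ref{entropy} controls only typical sums. An analogue of Theorem \ref{entropy} for collision probabilities would be needed.

\end{document}
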